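# Almost every equiregular subelliptic heat equation is null controllable in arbitrarily small time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Subelliptic heat equations have been expected to need a positive control time at step two, and to be uncontrollable at higher step. We show that for smooth coefficients the opposite is typical. On every closed equiregular sub-Riemannian manifold, of any dimension and step, almost every smooth potential makes the heat equation null controllable from every open set in every time. The same holds without potential for a dense set of smooth densities. On almost-Riemannian surfaces the critical step is four rather than two. This answers a question of Boulard, Hayat and Trélat.

## 1. Introduction

### 1.1 The problem

Let $M$ be a closed connected manifold of dimension $n\ge2$ with a smooth probability density $\nu$. Let $(X_i)$ be finitely many smooth real vector fields whose iterated brackets span $TM$. The *step* at a point is the least bracket length needed there, and $r$ denotes its maximum. Put
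$$\Delta=\sum_i X_i^*X_i,\qquad P=\Delta+V,$$
with $V$ real, and write $\|u\|_\omega=\|u\|_{L^2(\omega)}$. For a nonempty open set $\omega$, let $T(\omega)$ be the infimum of the times $T$ for which
$$\|e^{-TP}u\|^2\le C_T\int_0^T\|e^{-tP}u\|_\omega^2\,dt\qquad(u\in L^2).\tag{1}$$
Inequality (1) is equivalent to null controllability from $\omega$ in time $T$.

Let $E_\lambda$ be the span of the eigenfunctions of $P$ with eigenvalue at most $\lambda$. We say that $(S_\theta)$ holds if, for every nonempty open $\omega$,
$$\|u\|\le C_\omega\, e^{\lambda^\theta}\|u\|_\omega\qquad(u\in E_\lambda,\ \lambda\ge1).$$
If $(S_\theta)$ holds with $\theta<1$, the Lebeau–Robbiano iteration gives $T(\omega)=0$ for every $\omega$ [LR, Mi].

### 1.2 What was known

- For elliptic operators, $T(\omega)=0$ for every $\omega$ [LR, FI].
- For the Grushin and Heisenberg operators, which have step two, there are sets with positive or infinite minimal time [BCG, BC, Ko]. Grushin operators of higher step are never controllable from strips away from the singular line [BCG]. See [V, HWY] for recent extensions.
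- For analytic coefficients, eigenfunctions satisfy $\|u\|\le Ce^{c\lambda^{r/2}}\|u\|_\omega$, and this is sharp for Grushin operators [LL]. The exponent is at least one whenever $\Delta$ is not elliptic.
- For smooth potentials, even qualitative unique continuation can fail [Ba].
- On almost-Riemannian surfaces with analytic data, Boulard, Hayat and Trélat [BHT] compute the minimal time for thin collars around singular circles of step two. They prove $T(\omega)=\infty$ when $\omega$ stays away from a circle of constant step at least three.

The conjectures recorded in [Le, §5.1] predict small-time obstructions at step two and all-time obstructions at higher step. Special sets, such as bands containing the singular set, were known to escape these obstructions. The authors of [BHT, §4.4] ask whether a smooth Grushin surface can have $T(\omega)=0$ with $\omega$ away from a singular circle. To our knowledge, no smooth non-elliptic sub-Laplacian was known to have $T(\omega)=0$ for all $\omega$.

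### 1.3 Results

Let $D^j_x$ be the span at $x$ of the brackets of length at most $j$. Let $N(\lambda)$ be the eigenvalue counting function of $\Delta$. Set
$$Q(x)=\sum_j j\dim(D_x^j/D_x^{j-1}),\qquad Q=\min_xQ(x),\qquad \kappa=\limsup_{\lambda\to\infty}\frac{\log N(\lambda)}{\log\lambda}.$$
Always $Q\ge n$ and $Q/2\le\kappa<\infty$. The structure is *equiregular* if each $\dim D^j_x$ is constant, and then $\kappa=Q/2$.

Fix an auxiliary Riemannian metric with volume $\nu$ and distance $d_e$. Let $(e_j)_{j\ge1}$ be a real orthonormal basis of its Laplace eigenfunctions, in increasing order. Given a real $V_0\in C^\infty(M)$, $\delta>0$ and $q\ge2$, define the smooth random potential
$$V=V_0+\sum_{j\ge1}\xi_j\sigma_je_j,\qquad \sigma_j=\delta e^{-(\log j)^q},\tag{2}$$
where the $\xi_j$ are independent and uniform on $[-1,1]$.

**Theorem A.** *Assume $Q\ge3$, which is automatic if $n\ge3$. Almost surely, $(S_\theta)$ holds for every $\theta>\kappa/(Q-1)$. In particular, if $\kappa<Q-1$, then almost surely $T(\omega)=0$ for every nonempty open $\omega$. This applies to every non-Riemannian equiregular structure, with any $\theta>2/3$.*

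No analyticity is assumed. Even when $\kappa\ge Q-1$, the theorem gives almost sure quantitative unique continuation for sums of eigenfunctions.

Almost-Riemannian surfaces have $Q=2$ and need a finer argument.

**Theorem B.** *Let $n=2$, and let $M,\nu,X_i,V_0$ and the auxiliary metric be real analytic. Assume $\kappa/2+14/q<1$. Almost surely, $(S_\theta)$ holds for every $\theta>\kappa/2+14/q$, and so $T(\omega)=0$ for every nonempty open $\omega$.*

The threshold $\kappa<2$ and, for $\kappa>1$, the limiting exponent $\kappa/2$ are sharp, by the next result.

**Theorem C.** *Let the structure be smooth, let $V$ be any bounded real potential, and let $\overline\omega\subset\{Q(x)=Q\}$. Put $\mathfrak a=\limsup N(\lambda)/\lambda^Q$. If $\mathfrak a>0$, then $T(\omega)>0$. If $\mathfrak a=\infty$, then $T(\omega)=\infty$. If $\kappa>Q/2$, then $(S_\theta)$ fails for all $\theta<\kappa/Q$.*

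**Corollary D.** *Take $V=0$ and let the density vary.*

1. *For every equiregular structure, the smooth densities with $T(\omega)=0$ for all $\omega$ are $C^\infty$-dense.*
2. *The same holds on a surface with analytic vector fields of step at most three.*
3. *Suppose a smooth almost-Riemannian surface has a two-sided singular circle of constant step $r_0$, and $\overline\omega$ avoids the singular set. For every smooth density, $T(\omega)>0$ if $r_0=4$, and $T(\omega)=\infty$ if $r_0\ge5$.*

Part 2, applied to $\partial_x$ and $\sin x\,\partial_y$ on the torus, answers the question of [BHT] affirmatively. Part 1 disproves both conjectured obstructions in the smooth category, at every step and for all observation sets at once.

We do not claim that the exponent in Theorem A is optimal. The general analytic case remains open, as does the range $Q-1\le\kappa<Q$ when $n\ge3$.

### 1.4 Method

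At a typical parameter, a holomorphic family of matrices has locally constant approximate rank. So a low-energy state that is almost invisible from $\omega$ must remain almost invisible under all small changes of $V$.

A change of $V$ where the state is large acts as a source. At resolution $1/K$, an interface transmits about $K^{Q-1}$ independent signals. When $K^{Q-1}\gg N(\lambda)$, they cannot all be cancelled by adjusting the state. This gives Theorem A. Using the spectral parameter as well raises the count to $K^Q$, which explains Theorems B and C.

Cartan-type estimates in random potentials are familiar from work of Bourgain [Bg]. Lemma 3 uses De Giorgi's isoperimetric argument. Lemma 5 combines the Holmgren–Bony argument with Runge duality as in [RüS]. The eigenvalue splitting in Lemma 7 is a quantitative form of [A, CH]. Theorem C adapts the dimension counts of [Li, CM]; see also [KRS].

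## 2. Preliminaries

The constants $c,C>0$ change from line to line and never depend on the large integer $\lambda$. Integrals are taken against $\nu$, and $|A|=\nu(A)$. After adding a constant to $V_0$, we assume $\operatorname{Re}V\ge2$ in (2) for all complex $|\xi_j|\le4$.

### 2.1 Standard facts

Let $d$ be the sub-Riemannian distance and $B(x,\rho)$ its balls, with $\rho\le R_0:=1+\operatorname{diam}M$.

**(F1)** [NSW] One has $|B(x,\rho)|\asymp\sum_I|\det X_I(x)|\rho^{|I|}$. The sum is over $n$-tuples of brackets of length at most $r$, and $|I|$ is their total length. Hence $\nu$ is doubling and $|B(x,\rho)|\le C(\rho/R)^Q|B(x,R)|$ for $\rho\le R$. Also $c\,d_e\le d\le Cd_e^{1/r}$.

**(F2)** [J] On a ball $B$ of radius $\rho$, $\int_B|f-f_B|\le C\rho\int_B|Xf|$, where $f_B$ is the mean.

**(F3)** The Gaussian bounds of [JS] for the heat kernel and its derivatives give, for $\mu\ge1$,
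$$\mathbf 1_{P\le\mu}(x,x)\le \frac C{|B(x,\mu^{-1/2})|},\qquad N(\mu)\asymp\int\frac{1}{|B(x,\mu^{-1/2})|}.$$
They also give the interior estimate
$$\sup_{B(x,\rho/2)}|Xf|\le C\sup_{B(x,\rho)}\big(\rho^{-1}|f|+\rho|\Delta f|\big),$$
which holds for Hilbert-valued $f$ by duality.

**(F4)** [NS] Each ball $B$ of radius $\rho$ has a smooth cutoff $0\le\zeta\le1$, equal to one on $B$ and supported in $2B$, with $|\Delta\zeta|\le C\rho^{-2}$.

**(F5)** [RS] One has $\|f\|_{H^{1/r}}\le C(\|Xf\|+\|f\|)$. For each $i$ there is $l$ with $\|f\|_{C^i}\le C\sum_{j\le l}\|P^jf\|$, uniformly for complex $V$ in bounded subsets of $C^\infty$.

**(F6)** (Cartan's lemma [Lev].) Let $f$ be holomorphic on $|z|<4$, with $|f|\le e^a$ there and $\max_{|z|\le1}|f|\ge e^{-a}$. For $0<\beta<1/2$, we have $|f|\ge\beta^{Ca}$ on $|z|\le3$, outside discs whose radii sum to at most $\beta$.

### 2.2 Approximate kernels persist

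Let $J=J(\lambda)$ be an integer growing faster than every power of $\lambda$. Let $\xi$ be uniform in a cube of side $s$ in $\mathbb R^J$, and let $\mathcal P\subset\mathbb C^J$ be the concentric polydisc of radius $2s$.

**Lemma 1.** *Let $\Omega$ be holomorphic on $\mathcal P$ with values in a Hilbert space, and suppose $e^{-J}\le|\Omega|\le e^J$. Outside an event of probability $C/J$,*
$$|\Omega(\xi+h)-\Omega(\xi)|\le\tfrac14|\Omega(\xi)|\qquad(h\in\mathbb C^J,\ |h|_\infty\le sJ^{-8}).$$

*Proof.* On the polydisc of radius $s$, the Taylor polynomial $p$ of degree $D=CJ$ approximates $\Omega$ within $e^{-2J}$. So it suffices to treat $p$.

For a vector polynomial $f$ of degree at most $D$ in one real variable, the set $\{|f'|>t|f|\}$ is a union of at most $D+1$ intervals. On one of length $l$, Markov's inequality $\max|f'|\le2D^2l^{-1}\max|f|$ forces $l\le2D^2/t$.

Apply this with $t=J^6/s$, in each coordinate direction, to each tensor $\nabla^ip$ with $i<D$. Outside probability $CJD^4/(ts)=C/J$, we get $|\nabla^{i+1}p(\xi)|\le\sqrt J\,t\,|\nabla^ip(\xi)|$ for all $i$. Taylor's formula then gives
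$$|p(\xi+h)-p(\xi)|\le(e^{Jt|h|_\infty}-1)|p(\xi)|,$$
and $Jt|h|_\infty\le1/J$. ∎

**Lemma 2.** *Let $A(\cdot):E\to\mathcal Y$ be a holomorphic family on $\mathcal P$ of maps between Hilbert spaces, and let $0<\epsilon<1$. Suppose $\dim E$, $\log\|A\|$ and $\log(1/\epsilon)$ are at most $\lambda^C$. Outside probability $C/J$, the following hold on $|h|_\infty<sJ^{-8}$.*

1. *Every $u$ with $|A(\xi)u|\le C\epsilon|u|$ extends to a holomorphic family $u(h)$ with $|u(h)|\le C'|u|$ and $|A(\xi+h)u(h)|\le C'\epsilon|u|$.*
2. *Every $g\in\mathcal Y^*$ with $g\circ A(\xi)=0$ extends to a holomorphic family $g(h)$ with $|g(h)|\le2|g|$ and $|g(h)\circ A(\xi+h)|\le2\epsilon|g|$.*

*Proof.* Put $A_\epsilon=(A,\epsilon I):E\to\mathcal Y\oplus E$, and apply Lemma 1 to its top exterior power $\Omega$. The cosine of the angle between $\Omega(\xi)$ and $\Omega(\xi+h)$ is the product of the cosines of the principal angles between the two ranges.

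Hence $\operatorname{Ran}A_\epsilon(\xi+h)$ is the graph of a holomorphic contraction $S(h)$ over $\operatorname{Ran}A_\epsilon(\xi)$, with $S(0)=0$. Let $\pi$ be the orthogonal projection onto the latter range.

For (1), take $u(h)=(\pi A_\epsilon(\xi+h))^{-1}A_\epsilon(\xi)u$. For (2), the functional $(g,0)\circ(I-S(h)\pi)$ annihilates $\operatorname{Ran}A_\epsilon(\xi+h)$. Take its first component. ∎

**Spectral projections.** To apply these lemmas to (2), divide $[-1,1]^J$ into cubes of side $2/J$. Condition on the cube and on $(\xi_j)_{j>J}$, and let $V_c$ be the potential at the centre.

For fixed $a\ge1$, there is $\Lambda\in[a\lambda,(a+1)\lambda]$ at distance at least $\lambda^{-C}$ from the spectrum of $\Delta+V_c$. Throughout $\mathcal P$, the resolvent is then $O(\lambda^C)$ on $|z|=\Lambda$. The Riesz projection $\Pi(V)$ for this circle is holomorphic and differs from $\Pi(V_c)$ by $o(1)$.

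We use $\Pi(V)$ to identify its range with the fixed space $E=\operatorname{Ran}\Pi(V_c)$. Lemma 2 then produces families on a ball of radius $J^{-9}$.

## 3. Proof of Theorem A

Fix $\theta>\theta'>\kappa/(Q-1)$, and put $K=\lambda^{\theta'}$ and $k=\lambda^\theta$. Then $\theta'>1/2$ and $N(8\lambda)=o(K^{Q-1})$.

### 3.1 A signal crosses every thin interface

**Lemma 3.** *Fix $c_0,C_0>0$. There is $C_1$ such that the following holds for large $\lambda$, uniformly for real $V\ge1$ in a bounded subset of $C^\infty$. Let $\Lambda\in[\lambda,2\lambda]$, and let $B$ be a ball of radius $R\in[\lambda^{-C_0},R_0]$. Let $M=F\sqcup U\sqcup\mathcal E$ be a measurable partition with*
$$c_0\le\frac{|F\cap B|}{|B|}\le1-c_0,\qquad|\mathcal E\cap2B|\le\frac{|B|}{K\log\lambda}.$$
*Then there are a point $x\in F$ and a unit vector $\psi\perp E_{4\Lambda}$, vanishing outside $U$, such that the functions $w_j=(2\Lambda)^jP^{-j-1}\psi$ satisfy*
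$$|w_0(x)|\ge\lambda^{-C_1}+\sum_{j\ge1}|w_j(x)|,\qquad\sum_{j\ge0}\big(\|w_j\|_\infty+\|Xw_j\|_\infty\big)\le\lambda^{C_1}.\tag{3}$$

*Proof.* Put $\rho=R/K$ and $G=P^{-1}$.

*Step 1: many interface balls.* The function
$$\varphi(x)=\int_F(\rho-d(x,\cdot))_+\Big/\int_M(\rho-d(x,\cdot))_+$$
is $C/\rho$-Lipschitz. By doubling and Fubini, $\int_B\varphi$ and $\int_B(1-\varphi)$ are both at least $c|B|$.

For a small fixed $c_1$, let $I=\{x\in B:c_1<\varphi<1-c_1\}$. Either $|I|\ge c|B|$, or both $\{\varphi\le c_1\}$ and $\{\varphi\ge1-c_1\}$ fill a fixed fraction of $B$. In the second case, apply (F2) to $\varphi$ truncated at $c_1$ and $1-c_1$. In both cases $|I|\ge c|B|/K$.

Take a maximal $4\rho$-separated set $(x_b)$ in $I$, and put $B_b=B(x_b,\rho)$. The balls $2B_b$ are disjoint and $\sum|B_b|\ge c|B|/K$. Both $F$ and its complement fill a fixed fraction of each $B_b$.

Discard the balls with $|\mathcal E\cap2B_b|>|B_b|/\sqrt{\log\lambda}$. Their total measure is $o(|B|/K)$. By (F1), the number of remaining balls is
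$$n_0\ge cK^{Q-1}.$$
Let $S$ be the union of their doubles.

*Step 2: trace bounds.* Since $Q\ge3$, (F1) and (F3) give
$$\mathbf 1_{P\le\mu}(x,x)\le C_A\frac{(\rho^2\mu)^{3/2}}{|B_b|}\qquad(x\in2B_b,\ 1\le\mu\le A\rho^{-2}).$$
Sum over dyadic $\mu$. The diagonal of $G\mathbf 1_{P\le A\rho^{-2}}$ is at most $C_A\rho^2/|B_b|$ on $2B_b$, and the rest of $G$ has norm at most $\rho^2/A$. This has two consequences.

(a) The operator $\mathbf 1_SG\mathbf 1_S$ has fewer than $n_0/4$ eigenvalues above $C\rho^2$.

(b) For each fixed $\beta>0$, the operator $\mathbf 1_SG\mathbf 1_{S\cap\mathcal E}$ has $o(n_0)$ singular values above $\beta\rho^2/2$. Indeed, take $A=4/\beta$. By Cauchy–Schwarz, the low-energy part has trace norm $o(n_0\rho^2)$.

Next put $\alpha=\rho\Lambda^{1/2}=o(1)$, and for $j\ge1$ let
$$G_j=(2\Lambda)^jG^{j+1}\mathbf 1_{P>4\Lambda}\le2^{2-j}\Lambda G^2\mathbf 1_{P>4\Lambda}.$$
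The part of $G_j$ above energy $\rho^{-2}$ has norm at most $C2^{-j}\alpha^2\rho^2$. The rest, compressed to $S$, has trace at most $C2^{-j}\alpha n_0\rho^2$. Therefore:

(c) The eigenvectors of $\mathbf 1_SG_j\mathbf 1_S$ with eigenvalue above $2^{-j/2}\alpha^{1/2}\rho^2$, counted over all $j\ge1$, number at most $C\alpha^{1/2}n_0$.

*Step 3: the interface has large rank.* We claim that, for a small fixed $\beta$, the operator $\mathcal T=\mathbf 1_{S\cap F}G\mathbf 1_{S\setminus F}$ has at least $n_0/4$ singular values above $\beta\rho^2$.

Suppose not. With the cutoffs of (F4) and real coefficients $a_b$, put
$$v=\sum_ba_b\zeta_b,\qquad f_1=\mathbf 1_FPv,\qquad f_2=Pv-f_1.$$
Fewer than $3n_0/4$ linear conditions ensure
$$\|\mathcal Tf_2\|\le\beta\rho^2\|f_2\|,\qquad\|\mathcal T^*f_1\|\le\beta\rho^2\|f_1\|,\qquad\langle Gf_1,f_1\rangle\le C\rho^2\|f_1\|^2.$$
Choose $(a_b)\ne0$ satisfying them. Note that $\|f_i\|^2\le C\rho^{-4}\sum a_b^2|B_b|$.

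The function $y=Gf_1=v-Gf_2$ equals $\mathcal T^*f_1$ on $S\setminus F$, and equals $v-\mathcal Tf_2$ on $S\cap F$. Also $\|Xy\|^2\le\langle Gf_1,f_1\rangle$. Hence
$$\sum_b\int_{B_b}\big(\beta^{-2}|y-a_b\mathbf 1_F|^2+\rho^2|Xy|^2\big)\le C\sum_ba_b^2|B_b|.$$
This inequality therefore holds for a single $b$ with $a_b\ne0$. Normalize $a_b=1$.

Then $|y-\mathbf 1_F|<1/3$ on $B_b$ outside a set of measure $C\beta^2|B_b|$. Truncate $y$ at $1/3$ and $2/3$. The truncation takes each of these two values on a fixed fraction of $B_b$, and its gradient lives on the exceptional set. Now (F2) and Cauchy–Schwarz give $c|B_b|\le C\beta|B_b|$, which is false for small $\beta$.

*Step 4: choice of $\psi$.* By (b), the operator $\mathcal T_0=\mathbf 1_{S\cap F}G\mathbf 1_{S\cap U}$ has at least $n_0/5$ singular values $\sigma\ge\beta\rho^2/2$. Take the span of $\lfloor n_0/5\rfloor$ corresponding right singular vectors. In it, choose a unit $\psi$ orthogonal to $E_{4\Lambda}$ and to the vectors in (c). Then
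$$\|w_0\|_{S\cap F}\ge\beta\rho^2/2,\qquad\sum_{j\ge1}\|w_j\|_S=o(\rho^2).$$
This gives the first part of (3) at some $x\in F$.

Since $G$ preserves positivity, each of these singular vectors $f$ satisfies $|f|\le\sigma^{-2l}G^{2l}|f|$ for every $l$. So $\|\psi\|_\infty\le\lambda^C$ by (F5).

Finally, $G$ is bounded on $L^\infty$, a fixed power of $G$ maps $L^2$ to $L^\infty$, and $\|w_j\|\le2^{-j}$. Thus $\|w_j\|_\infty\le\lambda^C2^{-j}$. The gradient bounds follow from (F3), because $Pw_0=\psi$ and $Pw_{j+1}=2\Lambda w_j$. ∎

### 3.2 Invisible states cannot persist

By countability it suffices to treat one $\theta$ and one $\omega$. Take $J=\lceil e^{(\log\lambda)^2}\rceil$, and let $\Pi$ be the Riesz projection with $\Lambda\in[\lambda,2\lambda]$. Apply Lemma 2 to $A=\mathbf 1_\omega\Pi(V)$ with $\epsilon=e^{-k}$. By Borel–Cantelli, its conclusion almost surely holds for all large $\lambda$.

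Suppose it holds, and that a unit $u\in E_\lambda$ has $\|u\|_\omega\le e^{-k}$. We derive a contradiction for large $\lambda$.

*Step 1: a pointwise derivative bound.* Lemma 2 extends $u$ to a bounded holomorphic family in $\operatorname{Ran}\Pi(V)$ with $\|u\|_\omega\le Ce^{-k}$. Define the $\ell^2$-valued function
$$\mathbf u(x)=\big((P/2\Lambda)^iu(x)\big)_{i\ge0}.$$
By (F5), $\|\mathbf u\|_{C^1}\le\lambda^C$. If $Z$ denotes the left shift on $\ell^2$, then $P\mathbf u=2\Lambda Z\mathbf u$.

For each $x$, apply Lemma 1 to $(\mathbf u(x),e^{-k})$ on the cube of side $J^{-10}$ centred at $\xi$. By Fubini, at some real parameter in that cube,
$$|\partial_{\xi_j}\mathbf u(x)|\le J^{C}\big(|\mathbf u(x)|+e^{-k}\big)\qquad(j\le J,\ x\notin\mathcal E_0),\tag{4}$$
where $|\mathcal E_0|\le C/J$. We work at this parameter from now on. There $\|u\|\ge1/2$.

*Step 2: $\mathbf u$ is small inside $\omega$.* Let $\omega_1\Subset\omega$. The Gaussian bound gives $\|e^{-tP}u\|_{\omega_1}\le Ce^{-k}$ for $0\le t\le c/k$. For complex $|t|\le2c/k$, this norm is $e^{o(k)}$, because $\lambda=o(k^2)$.

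The two-constants theorem and Cauchy's inequality give $\|P^iu\|_{\omega_1}\le i!(Ck)^ie^{-ck}$. Use this for $i\le c'k/\log\lambda$, and use $\|P^iu\|\le C\Lambda^i$ for larger $i$. With the $C^1$ bound, we obtain
$$|\mathbf u|\le e^{-ck/\log\lambda}\quad\text{on each fixed compact subset of }\omega_1.$$

*Step 3: level sets.* There is a ball $B(x_0,\lambda^{-C_0})$ on which $|u|\ge1/4$. Fix a nonempty open $\omega_2\Subset\omega_1$. Fix $c_0<|\omega_2|$ so small that $c_0|2B|\le|B|/2$ for all balls. Let $C_1$ be given by Lemma 3, and put
$$L=k\lambda^{2C_1+1},\qquad\Phi=\log(|\mathbf u|+e^{-k}),\qquad\Phi^*(x)=\max_y\big(\Phi(y)-L\,d(x,y)\big).$$
Every maximizer lies within distance $2\lambda^{-2C_1-1}$ of $x$.

Let $H=(\log\lambda)^{q+1}$ and $F_i=\{\Phi^*\ge-iH\}$, for $1\le i\le K(\log\lambda)^3$. These sets increase and contain $B(x_0,\lambda^{-C_0})$. By Step 2 they avoid $\omega_2$.

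**Claim.** If $B$ has radius at least $\lambda^{-C_0}$ and $c_0\le|F_i\cap B|/|B|\le1-c_0$, then
$$|(F_{i+1}\setminus F_i)\cap2B|\ge\frac{|B|}{2K\log\lambda}.$$

Suppose not. Lemma 3 applies with $F=F_i$ and $U=M\setminus(F_{i+1}\cup\mathcal E_0)$, and gives $\psi$ and $x$. Let $x'$ be a maximizer for $\Phi^*(x)$. Then
$$|\mathbf u(x')|\ge\tfrac12e^{-iH},\qquad\Phi\le\Phi(x')+L\,d(x',\cdot).$$
So $|\mathbf u|\le C|\mathbf u(x')|$ on $B(x',1/L)$. By (F3) and the equation, $|X\mathbf u|\le CL|\mathbf u(x')|$ on half of this ball.

Let $\chi$ be the auxiliary heat kernel centred at $x'$ at time $\lambda^{-C_2}$, projected onto $e_1,\dots,e_J$. For large $C_2$, it differs by $O(e^{-k^2})$ from a probability density supported in $B(x',L^{-2})$. Moreover,
$$\sum_j|\langle\chi,e_j\rangle|/\sigma_j\le e^{C(\log\lambda)^q}.$$

Let $\dot{\mathbf u}$ be the derivative of $\mathbf u$ as $V$ moves in the direction $\chi$. Then $(P-2\Lambda Z)\dot{\mathbf u}=-\chi\mathbf u$. Apply $Z^j$, integrate against $w_j$, and sum over $j$. The left side telescopes, and we get
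$$\int\psi\,\dot{\mathbf u}=-\sum_{j\ge0}\int\chi\,w_j\,Z^j\mathbf u.$$

By (4), the left side has norm at most $e^{C(\log\lambda)^q}e^{-(i+1)H}$. By the Lipschitz bounds, the right side equals
$$-\sum_jw_j(x)Z^j\mathbf u(x')+o(\lambda^{-C_1})|\mathbf u(x')|.$$
Since $\|Z\|\le1$, (3) shows that this has norm at least $\lambda^{-C_1}e^{-iH}/4$. This contradicts the choice of $H$ and proves the claim.

*Step 4: conclusion.* By the claim, once $F_i$ has density at least $c_0$ in $B$, it reaches density above $1-c_0$ within $CK\log\lambda$ further steps. It then has density at least $c_0$ in $2B$.

Start from $B(x_0,\lambda^{-C_0})$ and double $O(\log\lambda)$ times. We get $|F_i|>1-c_0$ for some $i\le CK(\log\lambda)^2$. This is impossible, since $F_i$ avoids $\omega_2$. Theorem A is proved. ∎

## 4. Proof of Theorem B

### 4.1 Scales and regularity

We may assume $\theta<1$. Fix $\omega$ and a coordinate disc $\omega_1\Subset\omega$. In this section,
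$$L=\lambda^{2/q},\quad J=\lceil e^L\rceil,\quad K=\lceil\lambda^\theta/L^7\rceil,\quad k=\lambda^\theta/L,\quad k_1=k/L,$$
$$p=\frac q{q-1},\qquad\ell=k^{1/q},\qquad\varrho=e^{-\ell/\log\lambda},\qquad\gamma=e^{-L^2}.$$
The hypothesis on $\theta$ gives $N(5\lambda)=o(K^2)$.

Call a quantity *moderate* if it is $O(e^{CKL^4})$. Moderate quantities are $e^{o(k_1)}$. Call a $\lambda$-dependent function *regular* if
$$\|f\|_{C^m}\le Ae^{Cm^p}\quad\text{for all }m,\text{ with }A\text{ moderate}.$$
Regular functions form an algebra.

Let $\mathcal H$ be the complex Hilbert space with orthonormal basis $(\sigma_je_j)$. We use three facts.

**(R1)** $\|V\|_{C^m}\le Ce^{Cm^p}$, and $\|f\|_{C^m}\le Ce^{Cm^p}\|f\|_{\mathcal H}$.

**(R2)** Suppose $f$ is regular, $a\ge ck_1$, and $|\int f\chi|\le e^{-a}\|\chi\|_{\mathcal H}$ for all $\chi$. Then $\|f\|_\infty\le e^{-c'a}$.

**(R3)** If $R\ge2$ and $\|f\|_{C^m}\le R^{m+1}m!^2$ for all $m$, then $\|f\|_{\mathcal H}\le e^{C(\log R)^q}$.

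Indeed, analyticity gives $\|e_j\|_{C^m}\le(C(m+j))^{m+1}$, and $\sup_jj^m\sigma_j\le Ce^{Cm^p}$. This proves (R1).

Applying powers of the auxiliary Laplacian bounds the coefficients of a regular function by $CAe^{-c(\log j)^q}$. In (R2) they are also at most $e^{-a}/\sigma_j$. A weighted geometric mean of the two bounds proves (R2).

In (R3), the same method bounds the coefficients by $CR\exp(-c(\sqrt j/R)^{1/2})$, which suffices. Fixed cutoffs and rescaled bump functions will be of Gevrey order two, so that (R3) applies to them.

We regard the families from Lemma 2 as defined on a complex ball of $\mathcal H$ around $V$. This is legitimate: the coordinates $j>J$ change the maps involved by $O(e^{-\lambda^2/3})$, far below each $\epsilon$ used.

**Lemma 4.** *Let $|z|\le5\lambda$, and let $V$ be a complex potential satisfying (R1). If $\|f\|$ is moderate and $(P-z)f$ is regular, then $f$ is regular.*

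*Proof.* Let $(Y_a)$ be finitely many analytic fields spanning $TM$. Fix $m$, and put
$$R=\lambda^{C'}e^{C'm^{p-1}},\qquad\|f\|_{m,R}=\max_{|I|\le m}R^{-|I|}\|Y^If\|,$$
with $C'$ large. Since $\lambda^{C'm}\le e^{m^p+C(\log\lambda)^q}$, it suffices by Sobolev embedding to prove
$$\|f\|_{m,R}\le\max\big(\|f\|,\|(P-z)f\|_{m,R}\big).$$

Assume $\|(P-z)f\|_{m,R}\le\|f\|_{m,R}=1$. Leibniz's rule gives $\|\Delta f\|_{m,R}\le C\lambda$. By analyticity, for $X=X_i$ or $X_i^*$,
$$\|[Y^I,X]h\|\le\sum_{l\ge1}\binom{|I|}lC^ll!\,R^{|I|-l+1}\|h\|_{m,R}\le CmR^{|I|}\|h\|_{m,R}.$$
Put $b=\max_i\|X_if\|_{m,R}$. Commuting twice gives
$$\langle Y^I\Delta f,Y^If\rangle=\sum_i\|Y^IX_if\|^2+O(mbR^{2|I|}).$$
Thus $b^2\le C(\lambda+mb)$. By (F5), $\|Y^If\|_{H^{1/r}}\le C(m+\lambda)R^{|I|}$.

If $|I|\ge1$, then also $\|Y^If\|_{H^{-1}}\le CR^{|I|-1}$. Interpolation gives
$$\|Y^If\|\le C(m+\lambda)R^{|I|-1/(r+1)}<R^{|I|}.$$
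So the maximum is attained at the empty word, and $\|f\|=1$. ∎

### 4.2 Solutions without poles

Put $P_0=\Delta+V_0$.

**Lemma 5.** *Let $D$ be a sufficiently small coordinate disc. Let $s$ solve $P_0s=0$ and be holomorphic, with $|s|\le1$, on a fixed complex neighbourhood of $3\overline D$. For every large $j$, there is $g\in\mathcal H$ supported in $\overline{\omega_1}$ with*
$$\|g\|_{\mathcal H}\le C^j,\qquad\sup_{D/2}|P_0^{-1}g-s|\le Ce^{-j}.$$
*The constants do not depend on $s$.*

*Proof.* Choose a disc $\omega_D\Subset\omega_1\setminus3\overline D$. Let $\|v\|_*$ be the supremum of $|\int vg|$ over the unit vectors $g\in\mathcal H$ supported in $\overline{\omega_D}$. By Hahn–Banach and interior regularity, it suffices to prove
$$\Big|\int fs\Big|\le e^{-j}\|f\|+C^j\|P_0^{-1}f\|_*\qquad(f\in L^2(D)).$$
If this fails, then along a sequence $j\to\infty$ there are solutions $s_j$ and unit vectors $f_j$ such that $v_j=P_0^{-1}f_j$ satisfies
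$$\Big|\int f_js_j\Big|>e^{-j},\qquad\|v_j\|_*^{1/j}\to0.$$

Call a point *flat* if it has a neighbourhood on which $\sup_\varphi|\int v_j\varphi|^{1/j}\to0$. Here $\varphi$ runs over the test functions in that neighbourhood with $|\partial^\alpha\varphi|\le j^{|\alpha|}$ for $|\alpha|\le j$.

In this proof, cutoffs indexed by $j$ are Ehrenpreis cutoffs: their derivatives of order $i\le j+3$ are at most $(Cj)^i$ [Hö, §1.4]. Up to factors $C^j$, they preserve the class of test functions, and so do analytic changes of coordinates.

We use the following criterion. Suppose bounded cutoffs $\chi_j$ equal one on a fixed neighbourhood of a point, and
$$\sup_{|\tau|\le Aj}\Big|\int v_j\chi_je^{i\tau\cdot y}\Big|^{1/j}\to0\quad\text{for every }A.\tag{5}$$
Then the point is flat. This follows from Plancherel's formula, since $\|\widehat\varphi\|_{L^2(|\tau|>Aj)}\le(C/A)^j$. By (R3), all points of $\omega_D$ are flat.

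Let $\mathcal F$ be the relatively closed set of non-flat points of $M\setminus\overline D$. Suppose $\mathcal F$ has a noncharacteristic exterior normal at some point. In suitable analytic coordinates centred there, $\mathcal F\subset\{y_1\ge y_2^2\}$ and $dy_1$ is noncharacteristic.

By Cauchy–Kovalevskaya, solve $P_0h_t=e^{i\tau\cdot y}$ with zero Cauchy data on $y_1=t$. The solution is holomorphic in $(t,y)$ on a fixed neighbourhood of $0$ and bounded by $Ce^{C|\tau|}$.

Fix a small $\varepsilon$. Let $\vartheta_j(t)$ equal one for $t\le\varepsilon^2$ and zero for $t\ge2\varepsilon^2$. Then
$$h(y)=-\int_{y_1}^\infty\vartheta_j'(t)h_t(y)\,dt$$
solves $P_0h=\vartheta_j(y_1)e^{i\tau\cdot y}$ and vanishes for $y_1\ge2\varepsilon^2$. Let $\chi_j$ equal one on $|y|\le2\varepsilon$ and be supported in $|y|\le3\varepsilon$. Since $P_0v_j=0$ there,
$$\int v_j\chi_j\vartheta_je^{i\tau\cdot y}=-\int v_j[P_0,\chi_j]h.$$
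The function $[P_0,\chi_j]h$ is supported in a fixed compact set of flat points. It is an admissible test function up to a factor $C^je^{C|\tau|}$. So (5) holds and the point is flat, a contradiction.

Thus all exterior normals of $\mathcal F$ annihilate all the $X_i$. By Bony's theorem [Bo], $\mathcal F$ is invariant under their flows within the connected set $M\setminus\overline D$. As it misses $\omega_D$, Chow's theorem shows that it is empty.

Finally, take $\chi_j$ equal to one on $2D$ and supported in $3D$. Then $\int f_js_j=\int v_j[P_0,\chi_j]s_j$. The $j$-th root of its modulus tends to zero, a contradiction. ∎

Let $(a^{ij})$ be the matrix of the principal symbol. Its determinant is analytic and not identically zero, so it vanishes to bounded order. Hence there is a set $\mathcal N$ of at most $C\varrho^{-2}$ points, $\varrho$-dense for $d_e$, at which $\det(a^{ij})\ge\varrho^C$.

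Let $\mathcal G$ be the Hilbert space of polynomials $g(z)=\sum_{i<K}g_iz^i$ whose coefficients lie in $\mathcal H$ and are supported in $\overline{\omega_1}$.

**Lemma 6.** *Outside probability $C/J$, for every $x\in\mathcal N$ there are a moderate $g\in\mathcal G$ and a point $x'$ with $d_e(x,x')\le Ce^{-L}$ such that:*

1. *the function $w(z)=(P-z)^{-1}g(z)$ has no poles in $|z|\le5\lambda$;*
2. *$1/w(z,x')$ is moderate on $|z|\le3\lambda$, outside discs whose radii sum to at most $\gamma^4$.*

*Proof.* Cover $M$ by finitely many discs $D/4$, with $D$ as in Lemma 5 and $dy_1$ noncharacteristic. Centre the coordinates at $x$, and put $y^b=(0,be^{-L}/K)$ for $0\le b<K$.

Solve $P_0s_a=0$ with Lagrange interpolation polynomials as Cauchy data on $y_1=0$, so that $s_a(y^b)=\delta_{ab}$. These solutions are bounded by $e^{CKL}$ on a fixed complex neighbourhood. Lemma 5 gives sources $h_a$ with $\|h_a\|_{\mathcal H}\le e^{CKL}$ such that the matrix
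$$\mathcal M(z,V)=\big((\Delta+V-z)^{-1}h_a(y^b)\big)_{b,a}$$
satisfies $\mathcal M(0,V_0)=I+O(K^{-3})$. By the maximum principle, its entries are at most $e^{CKL}$ for $|z|\le1$ and complex $|\xi_j|\le4$.

Condition on $(\xi_j)_{j>J}$. These coordinates have a negligible effect, so $|\det\mathcal M(0,V)|\ge1/2$ when $\xi_1=\dots=\xi_J=0$. Write $(\xi_j)_{j\le J}=t\xi^*$ with $|\xi^*|_\infty=1$. Given $\xi^*$, the variable $t\in[0,1]$ has density at most $J$. Apply (F6) in $t$ with $\beta=J^{-3}$. Outside probability $C/J$, we obtain for all $x\in\mathcal N$
$$|\det\mathcal M(0,V)|\ge e^{-CK^2L^2}.$$

Now consider multiplication by $\mathcal M(z,V)$ on $(\mathbb C[z]/z^K)^K$. This is a block triangular matrix of size $K^2$. Its norm is at most $e^{CKL}$, and its determinant has modulus at least $e^{-CK^3L^2}$. So half of its singular values are at least $e^{-CKL^2}$.

For $g=\sum_af_a(z)h_a$, property (1) imposes at most $N(5\lambda)<K^2/2$ linear conditions on the polynomials $f_a$. Choose a unit vector $(f_a)$ satisfying them in the span of the corresponding singular vectors.

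For some $x'=y^b$ we then have $\max_{|z|\le1}|w(z,x')|\ge e^{-CKL^2}$. Also $|w|\le e^{CKL}$ on $|z|\le4\lambda$, by the maximum principle applied from a circle that avoids the spectrum. Now (F6) gives (2). ∎

### 4.3 Single eigenfunctions

**Lemma 7.** *Outside probability $\lambda^C/J$, every eigenvalue $E\le2\lambda$ is simple and lies at distance at least $\gamma$ from the rest of the spectrum. Moreover, its normalized eigenfunction satisfies $\|\phi\|_{\omega_1}>e^{-k_1}$.*

*Proof. Separation.* Take a Riesz projection with $\Lambda\in[2\lambda,3\lambda]$. Apply Lemma 2 to $Y\mapsto[P,\Pi Y\Pi]$, with Hilbert–Schmidt norms and $\epsilon=\gamma$.

Suppose two real orthonormal eigenfunctions $\phi,\phi'$ have eigenvalues within $\gamma$ of each other. Then $Y=\phi\otimes\phi'$ extends to a bounded holomorphic family with $[P,Y]=O(\gamma)$. Differentiate in a direction $\chi$ and compress to the span of $\phi$ and $\phi'$. This gives
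$$\Big|\int\chi\phi\phi'\Big|+\Big|\int\chi(\phi^2-\phi'^2)\Big|\le\gamma J^C\|\chi\|_{\mathcal H}.$$
Take for $\chi$ a bump of integral one and radius $\lambda^{-C}$, placed at a maximum of $|\phi+i\phi'|$. The left side is then bounded below. The right side tends to zero by (R3), a contradiction.

*Lower bound.* Subdivide into cubes of side comparable to $\gamma/\lambda$. On each cube containing a point with the separation just proved, the individual eigenprojections $\pi$ are holomorphic. Apply Lemma 2 to each $\mathbf 1_{\omega_1}\pi$ with $\epsilon=e^{-k_1}$. Assume also the conclusion of Lemma 6.

Suppose $\|\phi\|_{\omega_1}\le e^{-k_1}$. Then $\phi$ extends to a bounded holomorphic family of eigenfunctions on the $\mathcal H$-ball of radius $\gamma^2$, all of size $O(e^{-k_1})$ on $\omega_1$. In the rest of this proof, *small* means $O(e^{-ck_1})$.

Choose a disc $D$ of radius $\lambda^{-C}$ on which $|\phi|\ge1/2$, and a bump $\chi_0\ge0$ of integral one supported in $D$. For the potential $V+t\chi_0$ with $0\le t\le\gamma^3$, denote the eigenpair by $(E_t,\phi_t)$. Then $|\phi_t|\ge1/4$ on $D$, and so $dE_t/dt\ge c$.

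Take $g,w,x'$ from Lemma 6 with $x'\in D$. We can choose $t\in[\gamma^3/2,\gamma^3]$ so that $1/w(E_t,x')$ is moderate. For this $t$, the norm $\|(P-E_t)^{-1}\|$ is moderate too.

The projection $\pi_tg(E_t)$ is small, because $g$ is supported in $\overline{\omega_1}$. Solve
$$(P+t\chi_0-E_t)v=(I-\pi_t)g(E_t),\qquad\int v\phi_t=0.$$
By the separation and Lemma 4, $v$ is regular.

Differentiate the eigenvalue equation at $V+t\chi_0$ in an arbitrary direction $\chi$, and integrate against $v$. We get
$$\int\chi\,\phi_tv=-\int\dot\phi\,(I-\pi_t)g(E_t)=O(e^{-ck_1})\|\chi\|_{\mathcal H}.$$
By (R2), $\phi_tv$ is small, so $v$ is small on $D$. Hence
$$(P-E_t)(v-w(E_t))=-\pi_tg(E_t)-t\chi_0v$$
is small. Thus $v-w(E_t)$ is small in $L^2$, and uniformly by (R2). So $w(E_t,x')$ is small, a contradiction. ∎

### 4.4 Sums of eigenfunctions

Let $\Pi_1,\Pi_2$ be the Riesz projections for circles $\Gamma_1,\Gamma_2$ with radii in $[\lambda,2\lambda]$ and $[4\lambda,5\lambda]$. For $g\in\mathcal G$, put
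$$\operatorname{res}g=\sum_iP^i\Pi_2g_i.$$
Then $(P-z)^{-1}(g(z)-\operatorname{res}g)$ has no poles inside $\Gamma_2$.

Apply Lemma 2 to two families:

- the map $\mathbf 1_\omega\Pi_1$, with $\epsilon=e^{-\lambda^\theta}$;
- the map $\operatorname{Ran}\Pi_2(V_c)\to\mathcal G^*$ given by $e\mapsto(g\mapsto\int e\operatorname{res}g)$, with $\epsilon=e^{-\lambda}$.

Almost surely, these conclusions and those of Lemmas 6 and 7 hold for all large $\lambda$. Assume that they hold, and that a unit $u\in E_\lambda$ has $\|u\|_\omega\le e^{-\lambda^\theta}$. We derive a contradiction.

Put $U(z)=(P-z)^{-1}u$. For a scalar function $h$ on $\Gamma_1$, define
$$[h]=\sup\Big\{\Big|\oint_{\Gamma_1}fh\,dz\Big|:\ f\text{ holomorphic and }|f|\le1\text{ on }|z|<4\lambda\Big\}.$$
This seminorm vanishes on holomorphic functions, and $[fh]\le\|f\|_\infty[h]$.

**Step 1: a pointwise annihilator.** Fix $x\in\mathcal N$, with its $g,w,x'$. On an $\mathcal H$-ball of radius $J^{-9}$, Lemma 2 extends $u$ and $g$ holomorphically, with
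$$\|u\|_\omega\le Ce^{-\lambda^\theta},\qquad\|\operatorname{res}g\|\le e^{-\lambda/2}.$$
Extend $w$ by $w(z)=(P-z)^{-1}(g(z)-\operatorname{res}g)$. By Lemma 4 and contour integration, $u$ is regular, $U(z)$ is regular on $\Gamma_1$, and $w(z)$ is regular inside $\Gamma_2$. All these bounds are uniform on the ball.

Let $\chi_\omega$ be a cutoff supported in $\omega$ and equal to one near $\overline{\omega_1}$. We have $k^p=o(\lambda^\theta)$ and
$$\|\chi_\omega u\|_{H^i}^2\le\|\chi_\omega u\|\,\|\chi_\omega u\|_{H^{2i}}.$$
Hence $|P^ju|\le e^{-\lambda^\theta/3}$ on $\overline{\omega_1}$ for $j\le k$. For all $j$, $|P^ju|\le\lambda^C(2\lambda)^j$. Expanding $f$ in a power series gives
$$[U(\cdot,y)]\le e^{-ck}\qquad(y\in\overline{\omega_1}).\tag{6}$$

Let a dot denote differentiation in a direction $\chi\in\mathcal H$. Then $(P-z)\dot U=\dot u-\chi U$. Integrate against $fw$ over $M$ and over $\Gamma_1$. The term containing $\dot u$ is holomorphic and drops out, leaving
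$$\int\chi\oint fwU\,dz=-\oint f\int\dot U\,(g-\operatorname{res}g)\,dz=O(e^{-ck})\|\chi\|_{\mathcal H}.$$
The last bound comes from (6) and Cauchy's inequality.

By (R2), $[wU]\le e^{-ck}$ at every point of $M$, for all potentials in the half ball. Differentiate this bound and multiply by $w$. Since $\dot w$ is holomorphic in $z$, the term $\dot w\,wU$ is also small. At the original potential we obtain, at every point of $M$,
$$[w^2\dot U]\le e^{-ck}\|\chi\|_{\mathcal H}.\tag{7}$$

**Step 2: one annihilator works on a whole disc.** Put $F_x(z)=w(z,x')^2$. We claim that, for all $f$ as in the definition of $[\cdot]$,
$$\|f(P)F_x(P)u\|_{C^1(\{d_e(x,\cdot)<3\varrho\})}\le e^{-ck/(\log\lambda)^q}.\tag{8}$$

*Isothermal coordinates.* The complex null field
$$\partial_1+\frac{a^{12}+i\sqrt{\det(a^{ij})}}{a^{11}}\,\partial_2$$
is holomorphic on a complex ball of radius $\varrho^C$ around $x'$. Take its first integral equal to $y_2$ on $y_1=0$, and dilate it. This gives a complex coordinate $\zeta$, centred at $x'$ and defined for $|\zeta|<2$, in which
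$$P=\mathsf c\,(-\partial\bar\partial+\mathsf b\,\partial+\bar{\mathsf b}\,\bar\partial)+V.$$
The functions $\mathsf c^{\pm1}$ and $\mathsf b$, the coordinate change and its inverse all have $i$-th derivatives bounded by $\varrho^{-C(i+1)}i!$.

*Oscillating perturbations.* Put $\Xi=e^{c_1\ell}$. For complex $\tau$ with $\Xi/2\le|\tau|\le\Xi$, let $\mathsf e_\tau=e^{i(\tau\zeta+\bar\tau\bar\zeta)}$. Then
$$\mathsf e_\tau^{-1}(P-z)\mathsf e_\tau=\mathsf c|\tau|^2(I-S),\qquad S=\frac i\tau(\partial-\bar{\mathsf b})+\frac i{\bar\tau}(\bar\partial-\mathsf b)-\frac{P-z}{\mathsf c|\tau|^2}.$$

Let $\chi_0$ be a cutoff supported in $|\zeta|<1$ and equal to one near $0$. Use the direction $\chi=\mathsf c|\tau|^2\chi_0\mathsf e_\tau$. By (R3), $\|\chi\|_{\mathcal H}\le e^{Cc_1^qk}$. Fix $c_1$ so small that the right side of (7) is at most $e^{-ck/2}$.

Put $m=\lfloor c_2k/\ell\rfloor$, so that $m^{p-1}\le c_2^{p-1}\ell$. For small $c_2$ and $j\le m+1$, Leibniz's rule gives
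$$\|S^j(\chi_0U)\|_{C^i}\le e^{o(k)}(\lambda/\Xi)^j\varrho^{-C(i+j)}e^{C(i+j)^p}\le\Xi^{-j/2}e^{o(k)+C'i^p}.$$
Therefore $\beta_\tau=\sum_{j\le m}S^j(\chi_0U)$ satisfies, in $L^2$ and for $z\in\Gamma_1$,
$$(P-z)^{-1}(\chi U)=\mathsf e_\tau\beta_\tau+O(e^{-ck}).$$

Fix $f$, and set $b_\tau=\oint fw^2\beta_\tau\,dz$. By (7) and the equation for $\dot U$,
$$\mathsf e_\tau b_\tau=\oint fw^2(P-z)^{-1}\dot u\,dz+O(e^{-ck}).$$
The integral depends only on $\Pi_1\dot u$. So all the functions $\mathsf e_\tau b_\tau$ lie within $e^{-ck}$ of a single space of dimension $N_1\le N(2\lambda)$. We now measure norms in $L^2(|\zeta|<1)$; the change of measure costs only $\varrho^{-C}$.

*Almost orthogonality.* We have $\|b_\tau\|_{H^i}\le e^{o(k)+Ci^p}$. Suppose $\|b_\tau\|\ge e^{-c_3k}$. Interpolation with $i\approx(c_3k)^{1/p}$ gives, for small $c_3$,
$$\|\nabla b_\tau\|\le e^{Cc_3^{1/q}\ell}\|b_\tau\|\le\Xi^{1/2}\|b_\tau\|.$$
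Consider two such values of $\tau$ at distance at least $\Xi^{3/4}$. By integration by parts, the normalized functions $\mathsf e_\tau b_\tau$ have inner product $O(\Xi^{-1/4})$.

Since $\Xi^{1/4}\gg N_1$, there cannot be $N_1+1$ mutually separated values of this kind, provided $c_3$ is small. Thus $\|b_\tau\|<e^{-c_3k}$ outside $N_1$ discs of radius $\Xi^{3/4}$. By interpolation, $|b_\tau(0)|\le e^{-ck}$ for these $\tau$.

*Extracting derivatives.* The number $b_\tau(0)$ is a polynomial of degree at most $2m$ in $1/\tau$ and $1/\bar\tau$. By the Remez inequality in two real variables [BG], its coefficients of degree $j$ are at most $C^m\Xi^je^{-ck}$. Read off the coefficients of $\tau^{-j}$ and $\bar\tau^{-j}$. Since $m=o(k)$, we find at $\zeta=0$
$$[F_x(\partial-\bar{\mathsf b})^jU]+[F_x(\bar\partial-\mathsf b)^jU]\le e^{-ck}\Xi^j\qquad(j\le m).$$

This controls the pure derivatives of $U$, by induction. The mixed derivatives are obtained by differentiating
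$$\partial\bar\partial U=\mathsf b\,\partial U+\bar{\mathsf b}\,\bar\partial U+\mathsf c^{-1}\big((V-z)U-u\big).$$
The terms containing $u$ have seminorm zero. In both inductions, a derivative whose order is lower by $l$ has a coefficient that is holomorphic in $z$ and at most $e^{C\ell l}$. Returning to the original chart, we get
$$[F_x\,\partial_y^\alpha U(\cdot,x')]\le e^{-ck+C\ell|\alpha|}\qquad(|\alpha|\le m).$$

Apply Taylor's formula at $x'$ to the regular function $f(P)F_x(P)u$, to order $m'=\lfloor c_4(\ell/\log\lambda)^{q-1}\rfloor$. The Taylor polynomial is $O(e^{-ck})$, because $\ell m'=o(k)$. On a disc of radius $C\varrho$, the $C^1$ remainder is at most a moderate multiple of $e^{Cm'^p}(C\varrho)^{m'-1}$. For small $c_4$, this proves (8).

**Step 3: gluing.** Here *small* means $O(e^{-ck/(\log\lambda)^q})$. Write $u=\sum a_i\phi_i$ in eigenfunctions with eigenvalues $\lambda_i$, and choose $i$ with $|a_i|\ge N(\lambda)^{-1/2}$.

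By Lemma 6, on at least half of the circle $|z-\lambda_i|=\gamma/2$, all the numbers $1/F_x(z)$ with $x\in\mathcal N$ are moderate. Fix such a $z$, and put
$$\alpha_x(\mu)=\frac{F_x(\mu)}{F_x(z)},\qquad h_x(\mu)=\frac{1-\alpha_x(\mu)}{\mu-z},\qquad v_x=h_x(P)u.$$
The functions $\alpha_x$ and $h_x$ are holomorphic and moderate on $|\mu|<4\lambda$. They satisfy
$$(P-z)v_x=u-\alpha_x(P)u,\qquad h_x-h_y=h_x\alpha_y-h_y\alpha_x.$$

By (8), $(P-z)v_x-u$ is small on the disc of radius $3\varrho$ around $x$. Also $v_x-v_y$ is small in $C^1$ where two such discs overlap. By (6), every $v_x$ is small on $\omega_1$.

Glue the $v_x$ by a partition of unity at scale $\varrho$. The resulting function $v$ is small on $\omega_1$, and $(P-z)v-u$ is small on $M$. By Lemma 7, $\|(P-z)^{-1}\|\le2/\gamma$. Hence $\|(P-z)^{-1}u\|_{\omega_1}$ is small.

The function $(\lambda_i-z)(P-z)^{-1}u$ is holomorphic and bounded by one inside the circle. At the centre it equals $a_i\phi_i$. The logarithm of its $L^2(\omega_1)$ norm is subharmonic, so $|a_i|\,\|\phi_i\|_{\omega_1}$ is small.

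Since $k_1=o(k/(\log\lambda)^q)$, this contradicts Lemma 7. Theorem B is proved. ∎

## 5. Proofs of Theorem C and Corollary D

**Proof of Theorem C.** We may assume $V\ge0$. The set $\{Q(x)=Q\}$ is open, and $|B(x,\rho)|\asymp\rho^Q$ on its compact subsets.

Choose a smooth function $b$ with $b<0$ on $\overline\omega$, with $\{b\le1\}\subset\{Q(x)=Q\}$, and with no critical values in $[0,1]$. For $0\le s\le1$, put
$$\Omega_s=\{t\in\mathbb C:|t|<(2+s)T\}\times\{b<s\}.$$
Consider the space of functions $U(t,x)=e^{-tP}u(x)$ with $u\in E_\lambda$. Its dimension is $N'\ge N(\lambda-\|V\|_\infty)$.

For $(t,x)\in\Omega_s$, put $\delta_t=(2+s+\varepsilon)T-|t|$ and $\delta_x=s+\varepsilon-b(x)$. Use the holomorphic mean value inequality in $t$. Then use Moser's parabolic mean value inequality [SC] at spatial scale $\rho=c\min(\delta_x,\sqrt{\delta_t},1)$. Together they give
$$|U(t,x)|^2\le C\delta_t^{-2}\rho^{-Q}\|U\|^2_{L^2(\Omega_{s+\varepsilon})}.$$

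We may assume that $\|U\|_{L^2(\Omega_0)}$ is a norm on this space, since otherwise (1) fails. Let $(U_i)$ be an orthonormal basis for $L^2(\Omega_{s+\varepsilon})$. Then $\sum_i|U_i(t,x)|^2\le C\delta_t^{-2}\rho^{-Q}$. Put $T_1=\min(T,1)$. Integrating, and using $Q\ge2$, we get
$$\sum_i\|U_i\|^2_{L^2(\Omega_s)}\le C\big(\varepsilon^{-Q}+\varepsilon^{-1}(\varepsilon T)^{-Q/2}\big)\le C(\varepsilon\sqrt{T_1})^{-Q}.$$

Choose $1/\varepsilon=\lfloor c\sqrt{T_1}\,N'^{1/Q}\rfloor$, so that the right side is at most $N'/e$. By the arithmetic-geometric mean inequality, the Gram determinant on $\Omega_s$ is at most $e^{-N'}$ times the one on $\Omega_{s+\varepsilon}$.

After $1/\varepsilon$ steps, we find a unit $u\in E_\lambda$ with
$$\int_0^T\|e^{-tP}u\|_\omega^2\,dt\le C_T\|U\|^2_{L^2(\Omega_0)}\le C_Te^{-1/\varepsilon}\|U\|^2_{L^2(\Omega_1)}\le C_Te^{6T\lambda-1/\varepsilon}.$$
On the other hand, $\|e^{-TP}u\|^2\ge e^{-2T\lambda}$. So (1) forces
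$$c\sqrt{T_1}\,\mathfrak a^{1/Q}\le8T,$$
which proves the first two assertions.

For the last assertion, use $U=\cosh(t\sqrt P)u$ on $\Omega_s=(-1-s,1+s)\times\{b<s\}$. Moser's inequality for $\partial_t^2-P$ gives the pointwise factor $C\min(\delta_t,\delta_x)^{-Q-1}$, where now $\delta_t=1+s+\varepsilon-|t|$. Its integral is at most $C\varepsilon^{-Q}$. The same argument yields a unit $u\in E_\lambda$ with
$$\|u\|_\omega\le C\exp\big(2\sqrt\lambda-cN'^{1/Q}\big).$$
If $\kappa>Q/2$, this contradicts $(S_\theta)$ for every $\theta<\kappa/Q$. ∎

**Proof of Corollary D.** Take $V_0=0$ in (2). The normalized ground state $h$ of $P$, with eigenvalue $E_0$, is smooth and positive. It tends to one in $C^\infty$ as $\delta\to0$.

The operator $h^{-1}(P-E_0)h$ is the sub-Laplacian of the same vector fields for the density $h^2\nu$. It has the same times $T(\omega)$ as $P$. So part 1 follows from Theorem A, or from [LR] in the Riemannian case.

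On a surface, write locally $X_1=\partial_x$ and $X_i=a_i\partial_x+f_i\partial_y$. If the step is at most three, then near each point some $\partial_x^jf_i$ with $j\le2$ does not vanish. Hence, locally,
$$|\{|f_i|\le t\}|\le Ct^{1/2},\qquad|B(\cdot,\rho)|\ge c\rho^2(|f_i|+\rho^2),$$
the second bound by (F1). By (F3), $N(\lambda)\le C\lambda^{3/2}$, so Theorem B applies with $q=60$. Analytic densities are $C^\infty$-dense, and part 2 follows.

Near a two-sided circle of constant step $r_0$, the structure has the normal form $\partial_x,\ x^{r_0-1}e^{\varphi}\partial_y$ [BHT, Lemma 3.1]. Thus $|B(\cdot,\rho)|\le C\rho^{r_0+1}$ on the strip $|x|\le\rho$, and (F3) gives $N(\lambda)\ge c\lambda^{r_0/2}$. Since $Q=2$, Theorem C gives part 3. ∎

## References

[A] J. H. Albert, Genericity of simple eigenvalues for elliptic PDE's, *Proc. Amer. Math. Soc.* 48 (1975).

[Ba] H. Bahouri, Non prolongement unique des solutions d'opérateurs "somme de carrés", *Ann. Inst. Fourier* 36 (1986).

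[BC] K. Beauchard, P. Cannarsa, Heat equation on the Heisenberg group: observability and applications, *J. Differential Equations* 262 (2017).

[BCG] K. Beauchard, P. Cannarsa, R. Guglielmi, Null controllability of Grushin-type operators in dimension two, *J. Eur. Math. Soc.* 16 (2014).

[Bo] J.-M. Bony, Principe du maximum, inégalité de Harnack et unicité du problème de Cauchy pour les opérateurs elliptiques dégénérés, *Ann. Inst. Fourier* 19 (1969).

[BHT] V. Boulard, A. Hayat, E. Trélat, Minimal time for heat observability on almost-Riemannian surfaces, arXiv:2610.16568.

[Bg] J. Bourgain, An approach to Wegner's estimate using subharmonicity, *J. Stat. Phys.* 134 (2009).

[BG] Yu. Brudnyi, M. Ganzburg, On an extremal problem for polynomials in $n$ variables, *Math. USSR Izv.* 7 (1973).

[CH] M. Chatzakou, B. Helffer, Generic simplicity for self-adjoint operators under bounded potential perturbations, arXiv:2605.31368.

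[CM] T. Colding, W. Minicozzi, Weyl type bounds for harmonic functions, *Invent. Math.* 131 (1998).

[FI] A. Fursikov, O. Imanuvilov, *Controllability of Evolution Equations*, Seoul National University, 1996.

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.

[HWY] S. Huang, G. Wang, J. Yu, Observability and stabilizability for Grushin-type parabolic equations in the whole space, arXiv:2611.05821.

[J] D. Jerison, The Poincaré inequality for vector fields satisfying Hörmander's condition, *Duke Math. J.* 53 (1986).

[JS] D. Jerison, A. Sánchez-Calle, Estimates for the heat kernel for a sum of squares of vector fields, *Indiana Univ. Math. J.* 35 (1986).

[KRS] H. Koch, A. Rüland, M. Salo, On instability mechanisms for inverse problems, *Ars Inven. Anal.* (2021).

[Ko] A. Koenig, Non-null-controllability of the Grushin operator in 2D, *C. R. Math.* 355 (2017).

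[LL] C. Laurent, M. Léautaud, Tunneling estimates and approximate controllability for hypoelliptic equations, *Mem. Amer. Math. Soc.* 276 (2022).

[LR] G. Lebeau, L. Robbiano, Contrôle exact de l'équation de la chaleur, *Comm. Partial Differential Equations* 20 (1995).

[Le] C. Letrouit, Exact observability properties of subelliptic wave and Schrödinger equations, *Sém. Théor. Spectr. Géom.* 36 (2019–2021).

[Lev] B. Ya. Levin, *Lectures on Entire Functions*, Amer. Math. Soc., 1996.

[Li] P. Li, Harmonic sections of polynomial growth, *Math. Res. Lett.* 4 (1997).

[Mi] L. Miller, A direct Lebeau–Robbiano strategy for the observability of heat-like semigroups, *Discrete Contin. Dyn. Syst. B* 14 (2010).

[NS] A. Nagel, E. Stein, Differentiable control metrics and scaled bump functions, *J. Differential Geom.* 57 (2001).

[NSW] A. Nagel, E. Stein, S. Wainger, Balls and metrics defined by vector fields I, *Acta Math.* 155 (1985).

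[RS] L. Rothschild, E. Stein, Hypoelliptic differential operators and nilpotent groups, *Acta Math.* 137 (1976).

[RüS] A. Rüland, M. Salo, Quantitative Runge approximation and inverse problems, *Int. Math. Res. Not.* (2019).

[SC] L. Saloff-Coste, A note on Poincaré, Sobolev, and Harnack inequalities, *Int. Math. Res. Not.* (1992).

[V] R. Vanlaere, Non null-controllability properties of the Grushin-like heat equation on 2D-manifolds, arXiv:2503.00997.
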